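\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The fractional $p$-Laplace equation via Aronson's method]{Two-sided estimates and uniqueness for the parabolic fractional $p$-Laplace equation via Aronson's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic fractional $p$-Laplace equation for $p>2$, with a kernel that is only measurable in space and time. We prove that every nonnegative solution of finite mass is comparable, at all points and times, to an explicit nonlinear potential of its initial measure. For a Dirac mass this is the nonlinear counterpart of Aronson's two-sided heat kernel bound. We also prove that the Cauchy problem has exactly one solution for every finite signed measure. Both results rest on a weighted estimate of Aronson type in which the kernel is truncated at a radius depending on the point.
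\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Aronson \cite{Aro67,Aro68} proved that the fundamental solution of a uniformly parabolic equation in divergence form lies between two Gaussians, however rough the coefficients are. For linear nonlocal operators with kernels comparable to $|x-y|^{-d-\alpha}$, the corresponding theorem is due to Bass and Levin \cite{BaLe02} and to Chen and Kumagai \cite{ChKu03}. It says that the solution with initial measure $\mu\ge0$ satisfies
\begin{equation}\label{eq:linear}
u(t,x)\asymp\int_{\R^d}\frac{t}{(t^{1/\alpha}+|x-y|)^{d+\alpha}}\,\mu(\mathrm{d}y).
\end{equation}
Kassmann and Weidner \cite{KaWe23} later derived the upper bound, for time-dependent kernels, from a nonlocal version of Aronson's weighted $L^2$-estimate.

For nonlinear diffusion, the role of the heat kernel is played by the Barenblatt solution. Without superposition, however, it does not determine the solutions with other data. Two questions therefore arise. Is there a formula like \eqref{eq:linear} that is valid for all data and all measurable kernels? And does an initial measure determine the solution at all? We answer both for the fractional $p$-Laplacian with $p>2$.

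\subsection{Main results}
Let $d\ge1$, $s\in(0,1)$, $p\in(2,\infty)$ and $\sigma=sp$. We consider
\begin{equation}\label{eq:PDE}
\partial_tu(t,x)=\mathrm{p.v.}\int_{\R^d}|u(t,y)-u(t,x)|^{p-2}\big(u(t,y)-u(t,x)\big)\,k(t;x,y)\dd y
\end{equation}
in $(0,\infty)\times\R^d$. The kernel $k$ is measurable, satisfies $k(t;x,y)=k(t;y,x)$, and for some $0<\lambda\le\Lambda$,
\begin{equation}\label{eq:k}\tag{$k_{\asymp}$}
\lambda|x-y|^{-d-\sigma}\le k(t;x,y)\le\Lambda|x-y|^{-d-\sigma}.
\end{equation}
Solutions are understood in the weak sense of Definition \ref{def:sol}. We write $B_r(y)$ for the closed ball. For a finite measure $\mu\ge0$ and $t>0$, define
\begin{equation}\label{eq:rho}
\rho_t(y)=\max\big\{r\ge0:\ t\,\mu(B_r(y))^{p-2}\ge r^{d(p-2)+\sigma}\big\}.
\end{equation}
This radius is positive for $\mu$-almost every $y$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:k}. There is $C=C(d,s,p,\lambda,\Lambda)$ with the following property. If $u\ge0$ solves \eqref{eq:PDE} and its initial datum is a finite measure $\mu\ge0$, then for every $t>0$ and almost every $x\in\R^d$,
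\begin{equation}\label{eq:main}
C^{-1}U_t(x)\le u(t,x)\le C\,U_t(x),\qquad
U_t(x):=\int_{\R^d}\frac{\rho_t(y)^{\sigma}}{(\rho_t(y)+|x-y|)^{d+\sigma}}\,\mu(\mathrm{d}y).
\end{equation}
\end{theorem}

Thus each element of mass spreads like a stable heat kernel, with a width determined by the mass around it. Setting $p=2$ in \eqref{eq:rho} gives $\rho_t=t^{1/\sigma}$, and \eqref{eq:main} turns into \eqref{eq:linear}. For $\mu=M\delta_0$ we obtain the Aronson-type bound
\begin{equation}\label{eq:dirac}
u(t,x)\asymp\frac{M\,r(t)^{\sigma}}{(r(t)+|x|)^{d+\sigma}},\qquad r(t)=(M^{p-2}t)^{\frac1{d(p-2)+\sigma}}.
\end{equation}

Our second result is well-posedness for measure data of any sign. Narrow convergence means convergence against all bounded continuous functions.

\begin{theorem}\label{thm:unique}
Assume \eqref{eq:k}, and let $\mu$ be a finite signed measure.
\begin{enumerate}
\item[(i)] There is exactly one solution $u$ of \eqref{eq:PDE} with initial datum $\mu$. It is nonnegative if $\mu$ is.
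\item[(ii)] If $f_n\in L^1\cap L^2$ converge narrowly to $\mu$, then the solutions with data $f_n$ converge to $u$ in $L^1(\R^d)$ at every time $t>0$.
\item[(iii)] If $\mathcal B$ is the solution with the same kernel and datum $\mu(\R^d)\delta_0$, then $\|u(t)-\mathcal B(t)\|_{L^1}\to0$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

The closest earlier work is that of V\'azquez \cite{Vaz20}, who treats the model kernel $|x-y|^{-d-\sigma}$. He constructs the self-similar solution with datum $M\delta_0$, proves its uniqueness and the estimate \eqref{eq:dirac}, and shows that it attracts all integrable solutions of mass $M$. His arguments use scaling invariance, radial symmetry and explicit barriers. A measurable kernel destroys the first two. It also rules out smooth barriers when $s\ge1-1/p$, since the operator then need not map smooth functions to functions. To our knowledge, \eqref{eq:dirac} was open for measurable kernels, while \eqref{eq:main} and uniqueness for general measures were open even for the model kernel. The semigroup theory for integrable data is developed in \cite{MRT16}.

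For measurable kernels, the available theory is local. Boundedness is proved in \cite{Str19}, and H\"older continuity in \cite{Lia24}; see also \cite{KWZ26}. Prasad \cite{Pra26} recently proved an intrinsic Harnack inequality for $p>2$, including estimates of elliptic type. For the linear case, see \cite{LiWe25}. A Harnack inequality compares values of a solution with each other, whereas Theorem \ref{thm:main} computes them from the data.

For the second order equation $\partial_tu=\Delta_pu$, DiBenedetto and Herrero \cite{DiHe89} proved existence for measure data, and uniqueness for data attained in $L^1_{\mathrm{loc}}$. Kamin and V\'azquez \cite{KaVa88} proved uniqueness for Dirac masses. Barenblatt-type bounds with measurable coefficients are given in \cite{BRVV17}. For porous medium equations, uniqueness with nonnegative measure data follows from potential and duality methods \cite{Pie82,GMP15}. These use that the operator is linear in a function of $u$, which is not the case for \eqref{eq:PDE}.

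We do not treat $p<2$, where the decay of the fundamental solution changes \cite{Vaz21}. Our constants degenerate as $s\to1$, so we obtain nothing for second order equations.

\subsection{Strategy of proof}
The method of \cite{KaWe23} has three steps. One first removes the jumps longer than a fixed radius $\rho$. For the truncated equation, $\int Hu^2$ decreases in time if the weight $H$ satisfies
\begin{equation}\label{eq:KW}
C\int_{B_\rho(x)}\big(H^{1/2}(t,x)-H^{1/2}(t,y)\big)^2|x-y|^{-d-\alpha}\dd y\le-\partial_tH(t,x).
\end{equation}
A local maximum estimate then turns the weighted bound into a pointwise one. Finally, the long jumps are glued back by Meyer's decomposition.

We keep this scheme and change it in three places.

First, the diffusivity of \eqref{eq:PDE} is of size $u^{p-2}$, so no single truncation radius fits all points. We truncate at half of a Lipschitz function $\ell(x)$, chosen so that the expected size of $u(1,x)$ is $\ell(x)^{\sigma/(p-2)}$.

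Second, there is no Duhamel formula. The long jumps are therefore absorbed by the weight itself. This is possible for
\[
H_x(y)=\frac{\ell(y)^\sigma}{(\ell(x)+|x-y|)^{d+\sigma}},
\]
because $\ell$ grows strictly less than linearly.

Third, the data are measures, so the weighted estimate must hold in $L^1$. The functional $\int Hu$ has no dissipation with which to control short jumps. We add a convex term whose coefficient vanishes at time zero. A time factor of the form $\exp(-Ct^{c})$ then plays the part of the right-hand side of \eqref{eq:KW}.

The weighted estimate presupposes a pointwise bound, and it returns a better one. A continuity argument closes this loop. The interplay between mass and supremum, and the time-weighted power of $u$ in the test function, are modelled on \cite{DiHe89}.

The weighted estimate also shows that little mass travels further than $\ell$. This is the starting point for the lower bound. It also shows that two solutions with the same data nearly agree after averaging at scale $\ell$. Oscillation of their difference below that scale costs a definite amount of $L^1$-dissipation on each dyadic time interval. Since the total dissipation is finite, uniqueness follows. The dissipation of differences was used for Dirac data in \cite{Vaz20}.

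\subsection{Outline}
Section \ref{sec:prelim} fixes the notion of solution and provides a local maximum estimate. Section \ref{sec:method} develops the weighted estimate and proves Theorem \ref{thm:main}. Theorem \ref{thm:unique} is proved in Section \ref{sec:ext}. The appendix contains the proof of the contraction lemma.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C>0$ depend only on $d,s,p,\lambda,\Lambda$ unless stated otherwise. We write $B_r=B_r(0)$ and $\Phi(r)=|r|^{p-2}r$, and we set
\[
\omega=\frac1{p-2},\qquad a=\sigma\omega,\qquad D=d+a,\qquad \beta=\frac1{d(p-2)+\sigma}.
\]
Note that $a(p-2)=\sigma$ and $d\beta(p-2)+\sigma\beta=1$. Let
\begin{align*}
[f]^p&=\iint|f(x)-f(y)|^p|x-y|^{-d-\sigma}\dd x\dd y,\qquad \cF=\{f\in L^2(\R^d):[f]<\infty\},\\
\cE_t(f,g)&=\frac12\iint\Phi(f(x)-f(y))\,(g(x)-g(y))\,k(t;x,y)\dd x\dd y.
\end{align*}
Comparing $f$ with a mollification gives $\|f\|_p\le C([f]+\|f\|_2)$. Hence $\cF=L^2\cap W^{s,p}$.

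\begin{definition}\label{def:sol}
An \emph{energy solution} on $[\eta,\infty)$ is a function $u\in C([\eta,\infty);L^2)\cap L^p_{\mathrm{loc}}([\eta,\infty);\cF)$ such that $\frac{\mathrm d}{\mathrm dt}\int u\phi=-\cE_t(u,\phi)$ in the sense of distributions for every $\phi\in\cF$.

A \emph{solution with initial datum $\mu$} is a function $u$ that is an energy solution on $[\eta,\infty)$ for every $\eta>0$, satisfies $u(t)\in L^1$ for $t>0$, and satisfies $u(t)\dd x\to\mu$ narrowly as $t\searrow0$.
\end{definition}

We use the following standard facts.

\emph{Existence and chain rule.} For each $f\in L^2$ there is a unique energy solution with $u(\eta)=f$. This follows from the theory of monotone operators \cite[Chapter 2]{Lio69}. Let $g$ be Lipschitz, let $G(r)=\int_0^rg$, and let $h$ be bounded and Lipschitz. If $g(0)=0$ or $h\in W^{1,p}\cap L^2$, then mollification in time gives
\[
\frac{\mathrm d}{\mathrm dt}\int G(u)h=-\cE_t(u,g(u)h).
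\]
The same rule applies to differences of solutions. It holds with the usual extra terms if $h$ depends on $t$, or if $u$ is shifted by a Lipschitz function of $t$.

\emph{Scaling.} If $u$ solves \eqref{eq:PDE} and $Tm^{p-2}=r^\sigma$, then
\begin{equation}\label{eq:scaling}
(t,x)\mapsto m^{-1}u(t_0+Tt,\,x_0+rx)
\end{equation}
solves \eqref{eq:PDE} with another kernel satisfying \eqref{eq:k}. In particular, replacing $u$ by $t^\omega u(t\,\cdot)$ and $\mu$ by $t^\omega\mu$ reduces Theorem \ref{thm:main} to $t=1$.

\emph{Narrow convergence.} A narrowly convergent sequence of finite signed measures is bounded in total variation, and its variation measures are tight. Conversely, a sequence with these two properties has a narrowly convergent subsequence \cite[Theorem 8.6.2]{Bog07}. By the Arzel\`a--Ascoli theorem, narrow convergence is therefore uniform on each family of test functions that is uniformly bounded and uniformly Lipschitz.

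The next lemma is proved in the appendix.

\begin{lemma}[contraction]\label{lem:contr}
Let $u,u'$ be energy solutions on $[0,\infty)$ with the same kernel, and let $w=u-u'$.
\begin{enumerate}
\item[(i)] If $w(0)\le b$ for a constant $b\ge0$, then $w(t)\le b$ for all $t$.
\item[(ii)] If $w(0)\in L^1$, then $\|w(t)\|_1+c\int_0^t\cD(\tau)\dd\tau\le\|w(0)\|_1$, where
\[
\cD(\tau)=\iint_{\{w(\tau,x)w(\tau,y)\le0\}}|w(\tau,x)|^{p-1}|x-y|^{-d-\sigma}\dd x\dd y.
\]
\end{enumerate}
\end{lemma}

In particular, $|u|$ is bounded by the energy solution with datum $|u(0)|$.

We finish this section with a De Giorgi lemma in the style of \cite{DKP16,Str19,Lia24}. Let $v\ge0$ satisfy $v\in C([-1,0];L^2(B_2))$ and $\int_{-1}^0[v(t)]^p\dd t<\infty$. We call $v$ a \emph{subsolution} if
\begin{equation}\label{eq:sub}
\frac12\int(v-j)_+^2\zeta^p\dd x\Big|_{t}+\int_{-1}^t\cE_\tau\big(v,(v-j)_+\zeta^p\big)\dd\tau\le\frac12\int_{-1}^t\!\int(v-j)_+^2\,\partial_\tau\zeta^p\dd x\dd\tau
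\end{equation}
for all $j>0$, all $t\in[-1,0]$, and all Lipschitz functions $0\le\zeta\le1$ that vanish at time $-1$ and outside $B_{3/2}$. Nonnegative energy solutions are subsolutions.

\begin{lemma}[local maximum estimate]\label{lem:DG}
For $A\ge1$ and $\kappa\in(0,1)$ there is $\eps_0=\eps_0(A,\kappa)>0$ with the following property. Let $v$ be a subsolution such that, for almost every $t\in[-1,0]$,
\[
v(t)\le A\ \text{ in }B_2,\qquad\int_{\R^d} v(t,y)^{p-1}(1+|y|)^{-d-\sigma}\dd y\le A.
\]
If $\int_{-1}^0\int_{B_2}v\le\eps_0$, then $v(0)\le\kappa$ almost everywhere in $B_1$.
\end{lemma}

\begin{proof}
Constants may depend on $A$ and $\kappa$. For $i\ge0$ put
\[
j_i=\kappa(1-2^{-i-1}),\qquad Q_i=(-\tfrac12-2^{-i-1},0]\times B_{1+2^{-i-1}},\qquad E_i=|Q_i\cap\{v>j_i\}|.
\]
Let $\zeta$ equal $1$ on $Q_{i+1}$ and $0$ outside $Q_i$, with Lipschitz constant at most $C2^i$. Fix a time, and put $w=(v-j_i)_+$ and $S=\{w\zeta>0\}$.

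Consider a pair with $v(x)\ge v(y)$, and write
\[
J=(v(x)-v(y))^{p-1}\big(w\zeta^p(x)-w\zeta^p(y)\big).
\]
Only pairs with a point in $S$ contribute. Suppose first that $x,y\in B_2$. Put $\Delta=w(x)-w(y)$, $\bar\zeta=\max(\zeta(x),\zeta(y))$ and $e=|\zeta(x)-\zeta(y)|$. Distinguishing the cases $w(y)>0$ and $w(y)=0$, we get
\[
J\ge\Delta^{p-1}\big(w\zeta^p(x)-w\zeta^p(y)\big)\ge(\Delta\bar\zeta)^p-pA(\Delta\bar\zeta)^{p-1}e.
\]
Since $|w\zeta(x)-w\zeta(y)|\le\Delta\bar\zeta+Ae$, Young's inequality yields
\[
J\ge c|w\zeta(x)-w\zeta(y)|^p-Ce^p.
\]
If $y\notin B_2$, then $J\ge0$. If $x\notin B_2$, then $J\ge-Av(x)^{p-1}$. In these two cases the other point lies in $S\subset B_{3/2}$, and $|w\zeta(x)-w\zeta(y)|\le A$. Integrating, and using $\sigma<p$ and the tail bound, we obtain
\[
\cE_t(v,w\zeta^p)\ge c[w\zeta]^p-C2^{ip}|S|.
\]
Hence \eqref{eq:sub} gives
\[
\sup_t\int w^2\zeta^p\dd x+\int_{-1}^0[w\zeta]^p\dd t\le C2^{ip}E_i.
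\]

There is $q>p$ such that $\|f\|_q\le C[f]$ for all $f\in\cF$ supported in $B_2$; see \cite{DPV12}. Let $S_t$ be the time slice of $Q_{i+1}\cap\{v>j_{i+1}\}$. On it, $\zeta=1$ and $w\ge\kappa2^{-i-2}$. Therefore
\[
\sup_t|S_t|+\int|S_t|^{p/q}\dd t\le C^{i+1}E_i,\qquad\text{and so}\qquad E_{i+1}\le C^{i+1}E_i^{2-p/q}.
\]
Since $E_0\le2\eps_0/\kappa$, we have $E_i\to0$ if $\eps_0$ is small. Thus $v\le\kappa$ in $(-\frac12,0)\times B_1$. Continuity in time gives the claim.
\end{proof}

\section{Nonlinear Aronson method}\label{sec:method}

We begin with the truncation radii and the weights. Put $\theta=(d+\sigma)/(d+\sigma+a)<1$.

\begin{definition}
A \emph{scale function} is a $1$-Lipschitz function $\ell$ on $\R^d$ with $0<\inf\ell\le\sup\ell<\infty$ and
\begin{equation}\label{eq:growth}
\ell(y)\le2\,\ell(x)^{1-\theta}\big(\ell(x)+|x-y|\big)^\theta,\qquad x,y\in\R^d.
\end{equation}
We then write
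\[
W(x,y)=(\ell(x)+|x-y|)^{-d-\sigma},\qquad H_x(y)=\ell(y)^\sigma W(x,y).
\]
An \emph{$A$-weight} for $\ell$ is a positive, integrable, Lipschitz function $H$ such that
\begin{equation}\label{eq:H}
|\nabla H|\le\frac{AH}{\ell}\quad\text{a.e.},\qquad\quad\ell(y)^\sigma\int W(y,z)H(z)\dd z\le AH(y)\quad\text{for all }y.
\end{equation}
\end{definition}

The first condition in \eqref{eq:H} controls short jumps, and the second controls long jumps. The first implies that $H\in W^{1,p}\cap L^2$ and that
\begin{equation}\label{eq:Hloc}
|H(x)-H(y)|\le C_A\,H(x)\frac{|x-y|}{\ell(x)}\qquad\text{if }|x-y|\le\tfrac12\ell(x).
\end{equation}
Since $\ell$ is $1$-Lipschitz, we also have $W(x,y)\le2^{d+\sigma}W(y,x)$.

The following lemma is our version of the weighted estimate in \cite{KaWe23}.

\begin{lemma}[weighted estimate]\label{lem:Aronson}
Let $\ell$ be a scale function, $H$ an $A$-weight, and $\delta\in(0,\frac12]$. Let $u$ be an energy solution on $[0,\infty)$ with $|u(\tau)|\le\delta\tau^{-d\beta}\ell^a$ for $0<\tau\le1$. Then for $t\le1$,
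\begin{equation}\label{eq:Aronson}
\Big|\int(u(t)-u(0))H\Big|\le C_A\,\delta^{1-2/p}\int_0^t\tau^{\sigma\beta/p-1}\int|u(\tau)|H\dd x\dd\tau.
\end{equation}
In particular, if $u\ge0$, then $\int u(t)H\le C_A\int u(0)H$.
\end{lemma}

\begin{proof}
Let $\gamma=\frac{p-2}{p-1}$ and $0<\eta\le\delta\inf\ell^a$. Put $\bar u=|u|+\eta$ and
\[
m(\tau)=2\delta\tau^{-d\beta},\qquad e(\tau)=(\tau m^{p-2})^{1/p}=(2\delta)^{1-2/p}\tau^{\sigma\beta/p},\qquad\xi(\tau)=e\,m^{-\gamma}.
\]
Then $\bar u\le m\ell^a$, and hence
\[
z:=\xi\,(\bar u/\ell^a)^\gamma\le e\le1.
\]
Let $g(r)=\sgn(r)\big((|r|+\eta)^\gamma-\eta^\gamma\big)$ and $\tilde H=H\ell^{-a\gamma}$. The function $\tilde H$ also satisfies \eqref{eq:Hloc}. For either choice of sign, we test the equation with
\[
\psi=\pm H+\xi\tilde Hg(u).
\]
Note that $\xi\tilde H|g(u)|\le zH$, so that $|\psi|\le2H$.

The function $J(x,y)=\Phi(u(x)-u(y))(\psi(x)-\psi(y))$ is symmetric. Therefore
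\[
-\cE_\tau(u,\psi)\le\Lambda\iint_{\{|u(x)|\ge|u(y)|\}}J_-(x,y)\,|x-y|^{-d-\sigma}\dd y\dd x.
\]
Fix $x$, consider $y$ with $|u(y)|\le|u(x)|$, and put $\Delta=|u(x)-u(y)|\le2\bar u(x)$.

\emph{Long jumps: $|x-y|>\frac12\ell(x)$.} Here $J_-\le C\bar u(x)^{p-1}(H(x)+H(y))$ and $|x-y|^{-d-\sigma}\le CW(x,y)$. By \eqref{eq:H}, the integral over these $y$ is at most
\[
C\bar u^{p-1}\ell^{-\sigma}H\le Cm^{p-2}\bar uH=C\frac{e^p}\tau\,\bar uH,
\]
where all functions are evaluated at $x$.

\emph{Short jumps: $|x-y|\le\frac12\ell(x)$.} We write
\begin{align*}
\psi(x)-\psi(y)={}&\xi\tilde H(x)\big(g(u(x))-g(u(y))\big)\\
&\pm\big(H(x)-H(y)\big)+\xi g(u(y))\big(\tilde H(x)-\tilde H(y)\big).
\end{align*}
Between $u(x)$ and $u(y)$ we have $g'\ge\gamma\bar u(x)^{\gamma-1}$. Moreover, $\xi|g(u(y))|\tilde H(x)\le H(x)$. Hence \eqref{eq:Hloc} gives, again with all functions evaluated at $x$,
\[
J\ge H\Delta^{p-1}\Big(\gamma\frac{z\Delta}{\bar u}-C\frac{|x-y|}{\ell}\Big).
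\]
The right-hand side is negative only if $\Delta\le C\bar u|x-y|/(z\ell)$. Thus
\[
J_-\le CH\Big(\frac{\bar u}z\Big)^{p-1}\Big(\frac{|x-y|}\ell\Big)^p.
\]
By the choice of $\gamma$ and $\xi$,
\[
(\bar u/z)^{p-1}=\xi^{1-p}\,\bar u\,\ell^\sigma=\frac e\tau\,\bar u\,\ell^\sigma.
\]
Since $\sigma<p$, the integral over these $y$ is at most $C\frac e\tau\bar uH$.

Now let $G(r)=\int_0^rg$. Then $0\le\xi\tilde HG(u)\le e\bar uH$, and $\xi'=c\,\xi/\tau$. The chain rule and the two estimates above yield
\[
\frac{\mathrm d}{\mathrm d\tau}\Big(\pm\int uH+\xi\int G(u)\tilde H\Big)\le C\,\frac{e(\tau)}\tau\int\bar uH.
\]
The second term in the bracket is nonnegative and tends to $0$ as $\tau\to0$. We integrate over $(0,t)$ and let $\eta\to0$ to obtain \eqref{eq:Aronson}. The last assertion follows from Gronwall's lemma.
\end{proof}

We need two families of weights.

\begin{lemma}\label{lem:weights}
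There is $A=A(d,s,p)$ such that the following holds for every scale function $\ell$.
\begin{enumerate}
\item[(i)] Each $H_x$ is an $A$-weight, and
\begin{equation}\label{eq:3P}
\int H_x(z)\dd z\le C,\qquad\int H_x(z)W(y,z)\dd z\le CW(x,y).
\end{equation}
The family $(H_x)_{x\in\R^d}$ is uniformly bounded and uniformly Lipschitz.
\item[(ii)] If $|\phi|\le1$, $|\nabla\phi|\le1/\ell$ and $R\ge\sup\ell$, then $(2+\phi)(1+|\cdot|/R)^{-d-\sigma}$ is an $A$-weight.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:growth},
\[
H_x(z)\le2^\sigma\ell(x)^{(1-\theta)\sigma}(\ell(x)+|x-z|)^{-d-(1-\theta)\sigma}.
\]
This gives the first bound in \eqref{eq:3P}. By the triangle inequality,
\[
W(x,z)W(y,z)\le2^{d+\sigma}W(x,y)\big(W(x,z)+W(y,z)\big).
\]
Multiplying by $\ell(z)^\sigma$ and integrating gives the second bound, and with it the second condition in \eqref{eq:H}. Since $\ell(y)\le\ell(x)+|x-y|$, we have $|\nabla\log H_x|\le(d+2\sigma)/\ell$ and $H_x\le\ell^{-d}$. The remaining claims follow.

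(ii) The gradient condition is clear. For the other condition it suffices to consider $h=(1+|\cdot|/R)^{-d-\sigma}$. If $|z-y|\le(R+|y|)/2$, then $h(z)\le Ch(y)$. Otherwise $\ell(y)^\sigma W(y,z)\le CR^{-d}h(y)$. The claim follows from $\ell(y)^\sigma\int W(y,z)\dd z=C$ and $\int h=CR^d$.
\end{proof}

Combining the weighted estimate with Lemma \ref{lem:DG} removes the a priori assumption on $u$.

\begin{theorem}\label{thm:aux}
For every $\delta\in(0,\frac12]$ there is $\eps=\eps(\delta)>0$ with the following property. Let $t>0$, let $\ell$ be a scale function, and let $u$ be an energy solution with $u(0)=f\in L^1\cap L^2$. Assume that
\begin{equation}\label{eq:small}
t^\omega\int H_x|f|\le\eps\,\ell(x)^a\qquad\text{for all }x\in\R^d.
\end{equation}
Then for $0<\tau\le t$, and for all Lipschitz $\phi$ with $|\phi|\le1$ and $|\nabla\phi|\le1/\ell$,
\begin{align}
|u(\tau)|&\le\delta\,t^{-\omega}(t/\tau)^{d\beta}\,\ell^a,\label{eq:sup}\\
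\Big|\int\phi\,(u(\tau)-f)\Big|&\le\delta\,\|f\|_1.\label{eq:flux}
\end{align}
For constant $\ell\equiv L$, condition \eqref{eq:small} holds whenever $t^\omega\|f\|_1\le\eps L^D$.
\end{theorem}

\begin{proof}
By scaling we take $t=1$. For \eqref{eq:sup}, Lemma \ref{lem:contr} allows us to assume that $f$ is nonnegative and bounded. Let $u_\vartheta$ be the energy solution with datum $\vartheta f$, where $\vartheta\in[0,1]$, and put
\[
N(\vartheta)=\sup_{0<\tau\le1}\tau^{d\beta}\,\|u_\vartheta(\tau)/\ell^a\|_\infty.
\]
By Lemma \ref{lem:contr}(i) and $\inf\ell>0$, the function $N$ is continuous, and $N(0)=0$. It therefore suffices to show that $N(\vartheta)\le\delta$ implies $N(\vartheta)\le\delta/2$.

Assume $N(\vartheta)\le\delta$, and write $u=u_\vartheta$. Lemmas \ref{lem:Aronson} and \ref{lem:weights} give
\begin{equation}\label{eq:mass}
\int u(\tau)H_x\le C\eps\,\ell(x)^a,\qquad\tau\le1,\ x\in\R^d.
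\end{equation}
Fix $x_0$ and $\tau_0\in(0,1]$. Put $\ell_0=\ell(x_0)$ and $r=\frac14\tau_0^\beta\ell_0$, and define $m$ by $\frac12\tau_0m^{p-2}=r^\sigma$. Then
\[
m=c_1\tau_0^{-d\beta}\ell_0^a,\qquad mr^d=c_2\ell_0^D.
\]
By \eqref{eq:scaling}, $v(t,y)=m^{-1}u(\tau_0+\frac12\tau_0t,\,x_0+ry)$ is a subsolution on $[-1,0]$. With $z=x_0+ry$, we have
\[
v(t,y)^{p-2}\le C\,(\ell(z)/\ell_0)^\sigma,\qquad(1+|y|)^{-d-\sigma}\le\ell_0^{d+\sigma}W(x_0,z).
\]
The second inequality holds because $r\le\ell_0$. The first shows that $v\le C$ in $B_2$. Together with \eqref{eq:mass}, they give
\[
\int v(t,y)^{p-1}(1+|y|)^{-d-\sigma}\dd y\le\frac{C\ell_0^d}{mr^d}\sup_{\tau\le1}\int u(\tau)H_{x_0}\le C\eps.
\]
By H\"older's inequality, $\int_{B_2}v(t)\le C\eps^{1/(p-1)}$. Given $\kappa\in(0,1)$, Lemma \ref{lem:DG} thus applies if $\eps$ is small. It yields
\[
u(\tau_0)\le\kappa m\le C\kappa\,\tau_0^{-d\beta}\ell^a\qquad\text{a.e. in }B_r(x_0).
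\]
We choose $\kappa$ with $C\kappa\le\delta/2$. This proves \eqref{eq:sup}.

For \eqref{eq:flux}, apply \eqref{eq:Aronson} to the weights of Lemma \ref{lem:weights}(ii), once with $\phi$ and once with $0$. Subtract, use $\|u(\tau)\|_1\le\|f\|_1$, and let $R\to\infty$. This gives \eqref{eq:flux} with $C\delta^{1-2/p}$ in place of $\delta$, which suffices because $\delta$ is arbitrary. The last assertion holds because $H_x\le L^{-d}$.
\end{proof}

Taking $\phi=1$ and a large constant $\ell$ in \eqref{eq:flux}, and letting $\delta\to0$, we see that $\int u(\tau)$ is conserved.

Next we construct a scale function from a finite measure $\mu\ge0$. We work at time $1$, and write $\rho=\rho_1$, $U=U_1$ and $\nu=\rho^\sigma\mu$. The set $\{(y,r):\mu(B_r(y))\ge r^D\}$ is closed, and $r$ is bounded on it. So the maximum in \eqref{eq:rho} exists, and $\rho$ is bounded and upper semicontinuous. Moreover,
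\begin{equation}\label{eq:balls}
\mu(B_{\rho(y)}(y))=\rho(y)^D,\qquad\mu(B_r(y))\le r^D\quad\text{for }r\ge\rho(y).
\end{equation}
For $0<r\le R$, the set $B_R(x)\cap\{\rho\le r\}$ is covered by at most $(3R/r)^d$ balls of radius $r$ centred in it. Hence
\begin{equation}\label{eq:cover}
\mu\big(B_R(x)\cap\{\rho\le r\}\big)\le3^dR^dr^a.
\end{equation}
Letting $r\to0$ shows that $\rho>0$ $\mu$-almost everywhere. Now take $x=y$, $R=\rho(y)$ and $r=(2\cdot3^d)^{-1/a}R$. Then $\rho>r$ on at least half of the mass of $B_R(y)$, so
\begin{equation}\label{eq:nu}
\nu(B_{\rho(y)}(y))\ge c\,\rho(y)^{D+\sigma}.
\end{equation}

Let $K\ge1$ and $b\ge0$, with $b>0$ or $\mu\ne0$. Define $\ell(x)=\ell_{K,b}(x)$ as the positive solution of
\begin{equation}\label{eq:ell}
\ell(x)^a=b+K\int\frac{\nu(\mathrm{d}y)}{(\ell(x)+|x-y|)^{d+\sigma}}.
\end{equation}
It exists and is unique, because as functions of $\ell(x)$ the left-hand side increases from $0$ to $\infty$ and the right-hand side is positive and nonincreasing.

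\begin{lemma}\label{lem:ell}
The function $\ell=\ell_{K,b}$ has the following properties.
\begin{enumerate}
\item[(i)] It is $1$-Lipschitz, and it is a scale function if $b>0$.
\item[(ii)] For $L\ge1$ and all $y$, we have $\ell\ge c_L\,\rho(y)$ on $B_{L\rho(y)}(y)$.
\item[(iii)] We have $c\,U\le\ell^a\le b+CKU$.
\item[(iv)] For every $\eps>0$ there is $K=K(\eps)$, independent of $\mu$ and $b$, such that for $b>0$,
\[
\int H_x\dd\mu\le\eps\,\ell(x)^a\qquad\text{for all }x.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose $\ell(y)>\ell(x)+|x-y|$. Then $\ell(y)+|y-z|\ge\ell(x)+|x-z|$ for all $z$, so \eqref{eq:ell} gives $\ell(y)\le\ell(x)$, a contradiction. Thus $\ell$ is $1$-Lipschitz. It is bounded because $\nu$ is finite, and $\ell^a\ge b$.

To prove \eqref{eq:growth}, we may assume $\ell(y)\ge\ell(x)$. Then
\[
\ell(x)+|x-z|\le\Big(1+\frac{|x-y|}{\ell(y)}\Big)\big(\ell(y)+|y-z|\big).
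\]
Inserting this into \eqref{eq:ell} gives
\[
\ell(y)^{a+d+\sigma}\le(\ell(y)+|x-y|)^{d+\sigma}\ell(x)^a\le2^{d+\sigma}(\ell(x)+|x-y|)^{d+\sigma}\ell(x)^a,
\]
which implies \eqref{eq:growth}.

(ii) Let $z\in B_{L\rho(y)}(y)$ and suppose $\ell(z)\le\rho(y)$. By \eqref{eq:nu} and \eqref{eq:ell},
\[
\ell(z)^a\ge c\,\rho(y)^{D+\sigma}\big((L+2)\rho(y)\big)^{-d-\sigma}=c_L\,\rho(y)^a.
\]

(iii) By (i) and (ii), $\rho(y)+|x-y|\le C(\ell(x)+|x-y|)$. This gives the upper bound.

For the lower bound, we split the integral defining $U(x)$. The points with $\rho(y)+|x-y|>\ell(x)$ contribute at most $C\ell(x)^a$, by \eqref{eq:ell}. For $r=2^{-i}\ell(x)$ with $i\ge0$, the points with $r/2<\rho(y)+|x-y|\le r$ contribute at most
\[
(r/2)^{-d}\mu\big(B_r(x)\cap\{\rho\le r\}\big)\le Cr^a,
\]
by \eqref{eq:cover}. We sum over $i$.

(iv) Let $\eta\in(0,\frac13]$ and $E=\{\rho\ge\eta\ell\}$. By \eqref{eq:ell},
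\[
\int_EH_x\dd\mu\le\eta^{-\sigma}\int W(x,y)\,\nu(\mathrm{d}y)\le\eta^{-\sigma}K^{-1}\ell(x)^a.
\]
On $B_{\ell(z)/2}(z)$ we have $\ell\le\frac32\ell(z)$. So \eqref{eq:cover} gives
\[
\mu\big(B_{\ell(z)/2}(z)\setminus E\big)\le C\eta^a\ell(z)^D.
\]
Averaging over $z\in B_{\ell(y)/4}(y)$ and using \eqref{eq:Hloc}, we find
\[
H_x(y)\le C\int_{\{z:\,|y-z|\le\ell(z)/2\}}H_x(z)\,\ell(z)^{-d}\dd z.
\]
Fubini's theorem, \eqref{eq:ell} and \eqref{eq:3P} now yield
\begin{align*}
\int_{\R^d\setminus E}H_x\dd\mu&\le C\eta^a\int H_x(z)\,\ell(z)^a\dd z\\
&=C\eta^a\int H_x(z)\Big(b+K\int W(z,y)\,\nu(\mathrm{d}y)\Big)\dd z\le C\eta^a\ell(x)^a.
\end{align*}
We choose first $\eta$ small and then $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $t=1$.

\emph{Step 1: the upper bound.} Let $\eps=\eps(\frac12)$ be given by Theorem \ref{thm:aux}. Let $\ell=\ell_{K,b}$ with $K=K(\eps/2)$ and $b>0$. As $\eta\to0$, we have $\int H_xu(\eta)\to\int H_x\dd\mu$ uniformly in $x$, by Lemma \ref{lem:weights}(i). Since $\ell^a\ge b$, the function $f=u(\eta)$ satisfies \eqref{eq:small} for small $\eta$. Hence
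\[
u(1+\eta)\le\ell^a\le b+CKU.
\]
We let $\eta\to0$ and then $b\to0$.

For the lower bound we assume $\mu\ne0$, and from now on $\ell=\ell_{1,0}$. We keep the notation $W$. By Lemma \ref{lem:ell}(iii), it suffices to show that $u(1)\ge c\,\ell^a$.

\emph{Step 2: mass stays near its origin.} Let $r=\rho(y)>0$, and let $\chi$ be continuous with $1_{B_r(y)}\le\chi\le1_{B_{2r}(y)}$. Let $u_\eta\le u$ be the energy solution that starts from $\chi u(\eta)$ at time $\eta$. By \eqref{eq:balls}, its mass converges to a number in $[r^D,(2r)^D]$ as $\eta\to0$.

Choose $L_0$ with $\eps L_0^D=2^{D+1}$. For small $\eta$, Theorem \ref{thm:aux} applies to $u_\eta$ with $\delta=\frac12$ and the constant scale function $L_0r$. We use \eqref{eq:flux} with
\[
\phi=\Big(1-\frac{\dist(\cdot,B_{2r}(y))}{L_0r}\Big)_+
\]
and let $\eta\to0$. With $L=L_0+2$, this gives $\int_{B_{Lr}(y)}u(\tau)\ge\frac12r^D$ for $0<\tau\le1$. By H\"older's inequality,
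\begin{equation}\label{eq:retain}
\int_{B_{L\rho(y)}(y)}u(\tau)^{p-1}\ge c\,\rho(y)^{D+\sigma},\qquad0<\tau\le1.
\end{equation}

\emph{Step 3: summation.} By Vitali's covering lemma, there are points $y_i$, with $\rho_i=\rho(y_i)>0$,such that the balls $B_{L\rho_i}(y_i)$ are disjoint and the following holds. For every $y$ with $\rho(y)>0$ there is $i$ with
\[
\rho(y)\le2\rho_i\qquad\text{and}\qquad y\in B_i^*:=B_{3L\rho_i}(y_i).
\]
For $z\in B_i^*$ and any $x$, Lemma \ref{lem:ell} gives $\ell(x)+|x-z|\ge\ell(z)\ge c\rho_i$. So the values of $W(x,\cdot)$ on $B_i^*$ are comparable to each other. By \eqref{eq:ell}, \eqref{eq:balls} and \eqref{eq:retain},
\begin{equation}\label{eq:source}
\ell(x)^a\le\sum_i(2\rho_i)^\sigma\mu(B_i^*)\sup_{B_i^*}W(x,\cdot)\le C\int u(\tau,z)^{p-1}W(x,z)\dd z,\qquad0<\tau\le1.
\end{equation}

\emph{Step 4: the jumps act as a source.} This mechanism is familiar from nonlocal Harnack inequalities; compare \cite{Lia24,LiWe25}. Fix $x_0$, and put $\ell_0=\ell(x_0)$ and $\tilde u(\tau,y)=\ell_0^{-a}u(\tau,x_0+\ell_0y)$. By \eqref{eq:scaling}, $\tilde u$ is a solution, and we denote its energy form again by $\cE_\tau$. Estimate \eqref{eq:source} becomes
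\[
\int\tilde u(\tau,y)^{p-1}(1+|y|)^{-d-\sigma}\dd y\ge c_0.
\]
For $h\in(0,1)$ and $\tau\in[\frac12,1]$, define
\[
v=\big(h(2\tau-1)-\tilde u\big)_+,\qquad g=\big(\tilde u-h(2\tau-1)\big)_+.
\]
Since $g^{p-1}\ge2^{2-p}\tilde u^{p-1}-h^{p-1}$, assumption \eqref{eq:k} gives
\begin{equation}\label{eq:g}
\int g(\tau,y)^{p-1}k(\tau;x,y)\dd y\ge c-Ch^{p-1}\ge2h,\qquad x\in B_2,
\end{equation}
provided $h$ is small.

Let $\psi=(v-j)_+\zeta^p$, where $j>0$ and $\zeta$ is a cut-off function supported in $B_{3/2}$. By the chain rule,
\[
\frac12\frac{\mathrm d}{\mathrm d\tau}\int(v-j)_+^2\zeta^p=2h\int\psi+\cE_\tau(\tilde u,\psi)+\frac12\int(v-j)_+^2\,\partial_\tau\zeta^p.
\]
The integrands of $\cE_\tau(\tilde u,\psi)$ and $-\cE_\tau(v,\psi)$ agree unless, up to exchanging $x$ and $y$, we have $\psi(x)>0$ and $g(y)>0$. In that case $\psi(y)=v(y)=0$, and
\[
\Phi(\tilde u(x)-\tilde u(y))=-(v(x)+g(y))^{p-1}\le-\Phi(v(x)-v(y))-g(y)^{p-1}.
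\]
With \eqref{eq:g} we conclude that
\[
\cE_\tau(\tilde u,\psi)+2h\int\psi\le-\cE_\tau(v,\psi).
\]

Define $\hat v(t)=h^{-1}v(1+h^{2-p}t)$ for $-\frac12h^{p-2}\le t\le0$, and $\hat v(t)=0$ for earlier times. Since $v(\frac12)=0$, we have just shown that $\hat v$ satisfies \eqref{eq:sub}. Moreover,
\[
0\le\hat v\le1,\qquad\int_{-1}^0\int_{B_2}\hat v\le h^{p-2}|B_2|.
\]
We fix $h=h(d,s,p,\lambda,\Lambda)$ so small that Lemma \ref{lem:DG} applies with $\kappa=\frac12$. Then $\tilde u(1)\ge h/2$ in $B_1$. Since $\ell\le2\ell_0$ on $B_{\ell_0}(x_0)$, it follows that $u(1)\ge c\,\ell^a$ almost everywhere in that ball. As $x_0$ was arbitrary, the proof is complete.
\end{proof}

\begin{remark}
The upper bound in \eqref{eq:main} uses the lower bound on $k$ only through the inequality $\cE_t(f,f)\ge c[f]^p$. It therefore holds under a pointwise upper bound and coercivity, as in the linear result of \cite{KaWe23}.
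\end{remark}

\section{Extension: Uniqueness for signed measure data}\label{sec:ext}

All parts of Theorem \ref{thm:unique} follow from the next result. We allow the kernel to vary along the sequence, so that we can shift and rescale.

\begin{proposition}\label{prop:stab}
Let $k_n$ be kernels satisfying \eqref{eq:k}. Let $f_n,f_n'\in L^1\cap L^2$ converge narrowly to the same finite signed measure. Let $u_n,u_n'$ be the energy solutions with kernel $k_n$ and data $f_n,f_n'$. Then $\|u_n(T)-u_n'(T)\|_1\to0$ for every $T>0$.
\end{proposition}

\begin{proof}
It suffices to prove the claim along a subsequence of any given subsequence. We may thus assume that $|f_n|+|f_n'|$ has mass at most $M>0$ and converges narrowly to a measure $\tilde\mu$. Put $w_n=u_n-u_n'$. Fix $\delta\in(0,\frac12]$, and let $\eps=\eps(\delta)$ and $K=K(\eps/2)$.

\emph{Step 1: tightness.} Choose $R_0$ with $\int_{|x|>R_0}(|f_n|+|f_n'|)\le\delta M$ for all $n$, and $L$ with $\eps L^D=T^\omega M$. Apply \eqref{eq:flux} to the solutions with data $|f_n|$ and $|f_n'|$, taking $\ell\equiv L$ and $\phi=\min(\dist(\cdot,B_{R_0})/L,1)$. With $R=R_0+L$, comparison gives
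\begin{equation}\label{eq:tight}
\int_{|x|>R}\big(|u_n(\tau)|+|u_n'(\tau)|\big)\le2\delta M,\qquad\tau\le T.
\end{equation}

\emph{Step 2: a time with little dissipation.} Let $N\in\mathbb N$, and put $t_j=2^{-j}T$ for $0\le j<N$. Let $\ell_j$ be the scale function \eqref{eq:ell} for the measure $t_j^\omega\tilde\mu$, with parameters $K$ and $b=t_j^\omega M/|B_R|$. The integral of $U$ is a fixed multiple of the mass of the underlying measure. Hence Lemma \ref{lem:ell}(iii) gives
\begin{equation}\label{eq:int}
t_j^{-\omega}\int_{B_R}\ell_j^a\le CKM.
\end{equation}
By Lemma \ref{lem:ell}(iv) and narrow convergence, for large $n$ both $f_n$ and $f_n'$ satisfy \eqref{eq:small} with $t=t_j$ and $\ell=\ell_j$, for every $j<N$.

Let $\cD_n$ be the dissipation of $w_n$. By Lemma \ref{lem:contr}(ii), $\int_0^T\cD_n\le CM$. So there are $j<N$ and $\tau\in[t_j/2,t_j]$, both depending on $n$, such that
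\begin{equation}\label{eq:pigeon}
t_j\,\cD_n(\tau)\le CM/N.
\end{equation}
We write $w=w_n(\tau)$ and $\ell=\ell_j$.

\emph{Step 3: the averaged sign.} Define
\[
\phi(x)=\frac1{|B_{\ell(x)}|}\int_{B_{\ell(x)}(x)}\sgn w(y)\dd y.
\]
For $x'$ near $x$, the ball $B_{\ell(x')}(x')$ lies between the balls around $x$ of radii $\ell(x)\pm2|x-x'|$. Hence $|\phi|\le1$ and $|\nabla\phi|\le C/\ell$. Applying \eqref{eq:flux} to $u_n$ and $u_n'$, we get
\begin{equation}\label{eq:coarse}
\int w\phi\le C\delta M+\Big|\int\phi\,(f_n-f_n')\Big|.
\end{equation}
Only finitely many scale functions occur. So the functions $\phi$ are uniformly Lipschitz in $n$, and the last term tends to $0$ as $n\to\infty$.

Let $\pi(x)$ be the proportion of points $y\in B_{\ell(x)}(x)$ with $w(x)w(y)\le0$. Then
\[
|w|-w\phi\le2\pi|w|,\qquad\int\pi\,\ell^{-\sigma}|w|^{p-1}\le C\,\cD_n(\tau).
\]
For every $\eta>0$ we have the pointwise inequality
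\[
|w|\le\eta\,t_j^{-\omega}\ell^a+\eta^{2-p}\,t_j\,\ell^{-\sigma}|w|^{p-1}.
\]
We use it on $B_R$, together with \eqref{eq:int} and \eqref{eq:pigeon}. Outside $B_R$ we use \eqref{eq:tight}. This gives
\[
\int(|w|-w\phi)\le CM\big(\delta+\eta K+\eta^{2-p}N^{-1}\big).
\]

Choose $\eta=\delta/K$ and $N\ge\eta^{2-p}/\delta$. Since $\|w_n(T)\|_1\le\|w\|_1$, adding \eqref{eq:coarse} yields
\[
\limsup_{n\to\infty}\|w_n(T)\|_1\le C\delta M.
\]
As $\delta$ was arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
\emph{Uniqueness.} Let $u,u'$ be solutions with datum $\mu$. Apply Proposition \ref{prop:stab} with $f_n=u(1/n)$, $f_n'=u'(1/n)$ and $k_n=k(\cdot+1/n)$. Then $\|u(T+1/n)-u'(T+1/n)\|_1\to0$. Continuity in $L^2$ gives $u(T)=u'(T)$.

\emph{Existence and (ii).} Let $f_n\in L^1\cap L^2$ converge narrowly to $\mu$; mollifications of $\mu$ are an example. Let $u_n$ be the corresponding energy solutions. Applying Proposition \ref{prop:stab} to pairs of subsequences shows that $u_n(t)$ is a Cauchy sequence in $L^1$ for each $t>0$. Call its limit $u(t)$.

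By \eqref{eq:sup} with constant $\ell$, we have $u(\eta)\in L^1\cap L^\infty$ for $\eta>0$. By Lemma \ref{lem:contr}(ii), $u$ agrees on $[\eta,\infty)$ with the energy solution starting from $u(\eta)$.

It remains to identify the initial datum. Let $M=\sup_n\|f_n\|_1$, and let $\phi$ satisfy $|\phi|\le1$ and $|\nabla\phi|\le1/L$ for some $L>0$. Passing to the limit in \eqref{eq:flux} gives
\[
\Big|\int\phi\,u(t)-\int\phi\dd\mu\Big|\le\delta M\qquad\text{whenever }t^\omega M\le\eps(\delta)L^D.
\]
So $u(t)\to\mu$ against bounded Lipschitz functions. The family $(|u(t)|)_{t\le1}$ is bounded in $L^1$, and it is tight by \eqref{eq:tight}. Hence the convergence is narrow. If $\mu\ge0$, we can take $f_n\ge0$, and then $u\ge0$.

\emph{Proof of (iii).} Apply Proposition \ref{prop:stab} to
\[
u_n(t,x)=n^du(1+n^{1/\beta}t,nx),\qquad u_n'(t,x)=n^d\mathcal B(1+n^{1/\beta}t,nx).
\]
By \eqref{eq:scaling}, these are energy solutions with a common kernel. By conservation of mass, both data converge narrowly to $\mu(\R^d)\delta_0$. Hence $\|u(t)-\mathcal B(t)\|_1\to0$ along $t=1+n^{1/\beta}$. Since this norm is nonincreasing in $t$, the claim follows.
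\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:contr}]
Let $g$ be Lipschitz and nondecreasing with $g(0)=0$, and let $G(r)=\int_0^rg$. The function $\Phi$ is increasing and satisfies
\[
|\Phi(r)-\Phi(r')|\ge2^{2-p}|r-r'|^{p-1}.
\]
We test the difference of the two equations with $g(w)$ and obtain
\[
\int G(w(t))+2^{1-p}\lambda\int_0^t\!\iint\frac{|w(x)-w(y)|^{p-1}\,|g(w(x))-g(w(y))|}{|x-y|^{d+\sigma}}\dd x\dd y\dd\tau\le\int G(w(0)).
\]
The choice $g(r)=(r-b)_+$ proves (i).

For (ii), take $g(r)=\min(r_+/h,1)$ and let $h\searrow0$. Then $G(r)\nearrow r_+$, and Fatou's lemma gives
\[
\int w_+(t)+2^{2-p}\lambda\int_0^t\!\iint_{\{w(x)>0\ge w(y)\}}\frac{|w(x)|^{p-1}}{|x-y|^{d+\sigma}}\dd x\dd y\dd\tau\le\int w_+(0).
\]
Adding the same inequality with $u$ and $u'$ exchanged proves (ii).
\end{proof}

\end{document}
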